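\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

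\title[Index one minimal hypersurfaces in projective spaces]{Index one minimal hypersurfaces and the width of compact rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the closed two-sided minimal hypersurfaces of Morse index one in the complex and quaternionic projective spaces and in the Cayley plane. They are exactly the minimal tubes around projective subspaces, even if a singular set of codimension seven is allowed. This completes the classification in the compact rank one symmetric spaces. As applications, we determine the min-max hypersurface and the width of these spaces in every dimension. We also show that geodesic balls are the only isoperimetric regions up to a fraction of the total volume which does not depend on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

The min-max theory of Almgren and Pitts \cite{Pitts}, with the regularity theory of Schoen-Simon \cite{SS}, attaches a minimal hypersurface to the fundamental class of a closed Riemannian manifold $M$. Its area, counted with multiplicity, is the \emph{width} $W(M)$. When the Ricci curvature is positive, this hypersurface has a simple variational description. If $M$ is also simply connected, then by Zhou \cite{Zhou15,Zhou17} it has multiplicity one, Morse index one, and the least area among closed embedded minimal hypersurfaces (see also \cite{KMN}). T. Wang \cite{Wang} obtained the analogous description in the presence of a compact group of isometries.

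To identify the min-max hypersurface of a given space, one therefore needs to know the minimal hypersurfaces of index one. In higher dimensions these are known in very few spaces. In the round sphere they are the equators, by Simons \cite{Simons}. In $\R P^n$, do Carmo-Ritor\'e-Ros \cite{DRR} showed that the embedded two-sided ones are the quotients of the minimal Clifford hypersurfaces. Ram\'irez-Luna \cite{RL} used this to compute $W(\R P^n)$. In the other compact rank one symmetric spaces, the stable minimal submanifolds are classified \cite{LS,Ohnita}, and the index of a minimal hypersurface controls its first Betti number \cite{ACS}. To our knowledge, the index one problem has remained open in all of them, including $\C P^2$.

In this paper we solve it. Throughout, $M=\F P^n$ with $\F\in\{\C,\bH,\bO\}$ and $n\ge2$, where $n=2$ if $\F=\bO$. The sectional curvatures lie in $[1,4]$, and
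\[
\delta:=\dim_\R\F,\qquad d:=\delta n-1,\qquad m:=\delta(n+1)-2 .
\]
For $0\le k\le n-1$, put $a_k:=\delta(k+1)-1$ and $b_k:=m-a_k$. Let $T_k$ be the tube of radius $\arctan\sqrt{b_k/a_k}$ around a projective subspace $\F P^k$. It is a minimal hypersurface, congruent to $T_{n-1-k}$, and $T_0$ is a geodesic sphere.

\begin{theorem}\label{Thm: index}
Let $\Sigma$ be a closed two-sided minimal hypersurface in $\F P^n$, either smoothly immersed, or embedded with a singular set of codimension at least seven. Then $\Sigma$ has Morse index one if and only if it is congruent to one of the tubes $T_k$.
\end{theorem}

Since singularities are allowed, the theorem applies to min-max hypersurfaces in all dimensions.

\begin{theorem}\label{Thm: width}
Let $k=\lfloor (n-1)/2\rfloor$. The min-max hypersurface of $\F P^n$ corresponding to the fundamental class is congruent to $T_k$, and
\[
W(\F P^n)=\Area(T_k)=\frac{|\bS^{a_k}|\,|\bS^{b_k}|}{|\bS^{\delta-1}|}\Big(\frac{a_k}{m}\Big)^{a_k/2}\Big(\frac{b_k}{m}\Big)^{b_k/2}.
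\]
Every closed embedded minimal hypersurface in $\F P^n$ has at least this area.
\end{theorem}

\begin{remark}
We add three comments.
\begin{itemize}
\item[(i)] For example, $W(\C P^2)=3\sqrt3\,\pi^2/8$ and $W(\C P^3)=\pi^3/4$. The min-max hypersurface is a geodesic sphere precisely in the three projective planes.
\item[(ii)] Let $G=S^1$ or $S^3$ act on $\bS^{m+1}$ by the Hopf action. Theorem \ref{Thm: index} says that a closed embedded minimal $G$-hypersurface of equivariant index one is a Clifford hypersurface $\bS^{a_k}\times\bS^{b_k}$. For the circle actions on $\bS^5$ and $\bS^7$, the equivariant min-max hypersurfaces of \cite[Theorem 1.1]{Wang} are thus $\bS^1\times\bS^3$ and $\bS^3\times\bS^3$.
\item[(iii)] A recent preprint \cite{OpenAI} proves the Solomon-Yau conjecture that the smallest Clifford hypersurface has the least area among non-equatorial minimal hypersurfaces of the sphere. For odd $n$ that hypersurface is Hopf invariant, so the last sentence of Theorem \ref{Thm: width} also follows from \cite{OpenAI}. This does not cover even $n$ or the Cayley plane. We do not use \cite{OpenAI}.
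\end{itemize}
\end{remark}

The index one problem is closely related to the isoperimetric problem. In $\R P^n$, the isoperimetric regions are tubes around projective subspaces, by Ritor\'e-Ros \cite{RR} for $n=3$ and Viana \cite{Viana} in general. The same answer is expected in $\F P^n$ (cf. \cite{Berger}). There, the stability of tubes was studied by Barbosa-do Carmo-Eschenburg \cite{BCE}, and regions of very small volume are understood by perturbation methods \cite{MJ,Nardulli}. Our argument gives the following non-perturbative result, in which $H$ is the sum of the principal curvatures.

\begin{theorem}\label{Thm: iso}
{\rm(i)} Let $\Sigma$ be a closed two-sided hypersurface in $\F P^n$ with the regularity in Theorem \ref{Thm: index}. If $\Sigma$ has constant mean curvature $|H|\ge5\sqrt{\delta m}$ and is stable under volume preserving variations, then it is a geodesic sphere.

{\rm(ii)} There is a constant $c_0>0$, independent of $\F$ and $n$, so that every isoperimetric region in $\F P^n$ of volume at most $c_0\Vol(\F P^n)$ is a geodesic ball.
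\end{theorem}

The constant $5$ is not optimal, and we do not settle the isoperimetric problem for intermediate volumes.

\medskip
Let us describe the idea of the proof. We view $\F P^n$ as a set of Hermitian matrices. Along $\Sigma$ there are then three matrix-valued maps: the position $p$, the unit normal $\nu$, and the point $q$ at distance $\pi/2$ on the normal geodesic. We test the second variation with the entries of
\[
p+\nu B_1\qquad\text{and}\qquad q+\nu B_2 ,
\]
where the constant matrices $B_1,B_2$ make every entry orthogonal to the unstable direction. The use of test maps that are quadratic in the position and normal of a spherical lift, and this linear way of balancing them, come from do Carmo-Ritor\'e-Ros \cite{DRR}.

Over $\R$, the balancing matrices drop out of the second variation. Over $\C,\bH,\bO$ they do not, and nothing is known about their size. The new ingredient is a divergence identity for the Hopf distribution of $\Sigma$. It allows us to collect all terms containing $B_1,B_2$ into squares of the favorable sign, and the remaining terms cancel between the two maps. The vanishing of one square then forces $\Sigma$ to be a tube.

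\medskip
Section \ref{Sec: prelim} contains notation and basic facts. In Section \ref{Sec: test}, we estimate the second variation of the test maps. Section \ref{Sec: equality} treats the case of equality, and the case in which the test maps cannot be balanced. The three theorems are proved in Section \ref{Sec: proof}.

\section{Preliminary}\label{Sec: prelim}

\subsection{Projective spaces}
We refer to \cite{FK,Harvey} for this subsection. On square matrices over $\F$ with indices $0,\dots,n$, we use the inner product $\la X,Y\ra=\frac12\sum_{i,j}\operatorname{Re}(\overline{X_{ij}}Y_{ij})$. Let $\J$ be the space of Hermitian matrices, with the Jordan product $X\circ Y=\frac12(XY+YX)$. The form $\la X\circ Y,Z\ra$ is symmetric in $X,Y,Z\in\J$. The triple product
\[
\{X,Y,Z\}:=(X\circ Y)\circ Z+(Z\circ Y)\circ X-(X\circ Z)\circ Y
\]
equals $\frac12(XYZ+ZYX)$ if one of the matrices is real, or if all entries lie in an associative subalgebra of $\F$. The map $Y\mapsto\{X,Y,X\}$ is self-adjoint.

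We identify $M=\F P^n$ with the submanifold $\{p\in\J:p^2=p,\ \tr p=1\}$. Its Ricci curvature is the constant $\Ric=m+2(\delta-1)$. We use the following standard facts.
\begin{itemize}
\item The automorphisms of $\J$ act isometrically, and transitively on the unit tangent bundle of $M$. Every element of $\J$ is diagonalized by an automorphism.
\item If $K^*=-K$, with $\tr K=0$ when $\F=\bO$, then $Y\mapsto YK-KY$ is a derivation. A derivation $\cD$ is skew-adjoint, and $p\mapsto\cD p$ is a Killing field on $M$, which is zero only if $\cD=0$.
\item If $\F=\bO$, the automorphisms fixing the diagonal matrices act transitively on pairs of unit octonions placed in two of the three off-diagonal positions. Hence such an automorphism moves all entries of a given $D\in\J$ into one subfield $\C\subset\bO$.
\end{itemize}
Let $E_{ij}$ be the elementary matrices. A tangent vector $X$ at $p=E_{00}$ has non-zero entries only in the positions $(i,0),(0,i)$ with $i\ge1$. We identify it with the column $x=(X_{i0})\in\F^n$. For two tangent vectors,
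\begin{equation}\label{Eq: product}
X\circ Y=\la X,Y\ra p+\tfrac12(xy^*+yx^*),
\end{equation}
where the last term occupies the block $i,j\ge1$. The second fundamental form of $M\subset\J$ is $\sigma(X,Y)=2X\circ Y-4\la X,Y\ra p$. Its trace is $2\delta I-2\delta(n+1)p$. For a unit vector $\nu\in T_pM$, the matrix $q=\nu^2-p$ belongs to $M$, and the geodesic in the direction $\nu$ is
\begin{equation}\label{Eq: geodesic}
t\mapsto \cos^2t\;p+\sin t\cos t\;\nu+\sin^2t\;q .
\end{equation}
For $S\in\J$ we have $S\circ p\in\R p\oplus T_pM$. Its tangential part is half the gradient of $\la S,\cdot\ra$ on $M$.

\subsection{Hypersurfaces and the index form}

\begin{definition}
A \emph{closed hypersurface} $\Sigma^d$ of $M$ is either a compact smoothly immersed hypersurface without boundary, or an embedded hypersurface with the following properties: it is the regular part of its closure, $\overline\Sigma\setminus\Sigma$ has Hausdorff dimension at most $d-7$, and $\Area(\Sigma\cap B_r)\le Cr^d$ for all balls $B_r$.
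\end{definition}

From now on, $\Sigma$ is a closed hypersurface with unit normal $\nu$, shape operator $A=-\nabla\nu$, and constant mean curvature $H=\tr A$. Integrals are taken over $\Sigma$. Set
\[
V:=|A|^2+\Ric,\qquad L:=\Delta+V,\qquad Q(f,g):=\int\la df,dg\ra-V\la f,g\ra ,
\]
and $Q(f):=Q(f,f)$. The \emph{index} is that of $Q$ on $C_c^\infty(\Sigma)$. We say $\Sigma$ is \emph{stable under volume preserving variations} if $Q\ge0$ on functions in $C_c^\infty(\Sigma)$ of mean zero; this implies index at most one. We call a scalar or matrix-valued function \emph{tame} if it is bounded, locally Lipschitz, and has its gradient in $L^2$.

\begin{lemma}\label{Lem: cutoff}
Suppose $\Sigma$ has index at most one. Then $\Sigma$ is connected, $\int V<\infty$, and:
\begin{itemize}
\item[(i)] $\int\dv X=0$ for each smooth tangent field $X\in L^2$ with $\dv X\in L^1$;
\item[(ii)] $\int\la X,\nu\ra=0$ for each Killing field $X$ of $M$;
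\item[(iii)] there is a bounded function $\rho$ so that $Q(f)\ge0$ for all tame $f$ with $\int\rho f=0$. If $\Sigma$ is stable under volume preserving variations, $\rho$ can be any non-zero constant.
\end{itemize}
\end{lemma}

\begin{proof}
The usual covering argument (cf. \cite{MR}) gives compactly supported functions $0\le\chi_j\le1$ with $\int|d\chi_j|^2\to0$, which equal $1$ on any given compact subset of $\Sigma$ for large $j$. Since $V\ge\Ric>0$, every component of $\Sigma$ is unstable. So $\Sigma$ is connected, and there is $g\in C_c^\infty(\Sigma)$ with $Q(g)<0$. Then $Q\ge0$ on the $Q$-orthogonal complement of $g$. Applying this to $\chi_j-\chi_{j_0}$ with $j_0$ large and $j\to\infty$ gives $\int V<\infty$.

Hence $Q(\chi_jf)\to Q(f)$ for tame $f$. This gives (iii) with $\rho=Lg$, or with $\rho$ constant in the volume preserving case, after correcting $\chi_jf$ by a small multiple of a fixed function. Multiplying by $\chi_j$ also proves (i). Finally, the contraction of the volume form with a Killing field is closed, hence exact because $H^d(M;\R)=0$. So (ii) follows from (i).
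\end{proof}

\subsection{Tubes}
Let $E\in\J$ be an idempotent of trace $k+1\le n$. Then $\tr(E\circ p)=\cos^2r$, where $r$ is the distance from $p$ to a subspace $\F P^k$. The tube of radius $r$ has principal curvatures $\cot r$, $-\tan r$, $2\cot2r$, with multiplicities $\delta(n-k-1)$, $\delta k$, $\delta-1$. Thus
\begin{equation}\label{Eq: tube}
\begin{gathered}
H=b_k\cot r-a_k\tan r,\qquad V=m+b_k\cot^2r+a_k\tan^2r,\\
\Area=|\bS^{a_k}|\,|\bS^{b_k}|\,|\bS^{\delta-1}|^{-1}\cos^{a_k}r\,\sin^{b_k}r .
\end{gathered}
\end{equation}
Replacing $E$ by $I-E$, we may assume $2k\le n-1$. The tube is then a bundle over $\F P^k$ whose fiber is a sphere of dimension at least $3$, so it is simply connected. The next lemma is well known (cf. \cite{BCE}).

\begin{lemma}\label{Lem: tubes}
Each $T_k$ has index one. Among them, the area is smallest exactly for $k=\lfloor(n-1)/2\rfloor$ and $k=\lceil(n-1)/2\rceil$.
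\end{lemma}

\begin{proof}
On $T_k$ we have $V=2m$, so we must show that the non-zero eigenvalues of $-\Delta$ are at least $2m$. If $\F\ne\bO$, an eigenfunction lifts by the Hopf map to an even eigenfunction on $\bS^{a_k}(\sqrt{a_k/m})\times\bS^{b_k}(\sqrt{b_k/m})$. Its eigenvalue is $m\,i(i+a_k-1)/a_k+m\,j(j+b_k-1)/b_k$ with $i+j$ even, which is $0$ or at least $2m$.

If $\F=\bO$, then $T_0$ is the geodesic sphere with $\sin^2r=15/22$. Its Laplacian is $\sin^{-2}r\,(\Delta_{\bS^{15}}+\tan^2r\,\Delta_{v})$, where the Laplacian $\Delta_v$ along the Hopf fibers commutes with $\Delta_{\bS^{15}}$. Linear functions have eigenvalue $\frac{22}{15}(15+15)=2m$. Harmonics of higher degree have eigenvalues at least $\frac{22}{15}\cdot32$.

Finally, $a_k+b_k=m$, and $a\mapsto\log(|\bS^a|a^{a/2})$ is strictly convex. Indeed, its second derivative with respect to $x=a/2$ is $\frac1x-\sum_{j\ge0}(x+\frac12+j)^{-2}>0$.
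\end{proof}

\section{Second variation of the test maps}\label{Sec: test}

In this section, $\Sigma$ has constant mean curvature and index at most one. We regard the position $p$, the normal $\nu$, and $q=\nu^2-p$ as maps $\Sigma\to\J$. They are tame by Lemma \ref{Lem: cutoff}, and $|p|^2=|q|^2=\frac12$.

\subsection{Structure equations}
At a given point of $\Sigma$, we can apply an automorphism so that
\[
p=E_{00},\qquad \nu=E_{01}+E_{10},\qquad q=E_{11}.
\]
We call this an \emph{adapted frame}. Then $T\Sigma=\cV\oplus\cH$, where $\cV=\{(\eta,0,\dots,0):\eta\in\operatorname{Im}\F\}$ is the \emph{Hopf distribution} and $\cH=\{x\in\F^n:x_1=0\}$. Let $\cW\subset\J$ consist of the matrices supported in the positions $(j,1),(1,j)$ with $j\ge2$. For $X\in T\Sigma$, set
\[
\Pi X:=2q\circ X,\qquad X^\sharp:=2\nu\circ X .
\]
Then $\Pi$ is the orthogonal projection onto $\cV$. The map $\sharp$ vanishes on $\cV$. On $\cH$ it is the isometry onto $\cW$ which moves column $0$ to column $1$, and its inverse is again $2\nu\circ(\cdot)$.

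Let $\{e_i\}_{i=1}^d$ be an orthonormal basis of $T\Sigma$ whose first $\delta-1$ vectors $e_a=(\eta_a,0,\dots,0)$ span $\cV$. Define
\[
\alpha:=\sum_a\la Ae_a,e_a\ra,\qquad w_a:=Ae_a-\Pi Ae_a\in\cH,\qquad W:=2\sum_ae_a\circ w_a .
\]
By \eqref{Eq: product}, $W=-(\sum_aw_a\eta_a)^\sharp\in\cW$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{Eq: CS}
|\Pi A|^2=\sum_a|Ae_a|^2\ge\frac{\alpha^2+|W|^2}{\delta-1}.
\end{equation}

\begin{lemma}\label{Lem: structure}
For $X\in T\Sigma$, we have
\begin{equation}\label{Eq: first}
d\nu(X)=-AX+X^\sharp,\qquad dq(X)=-(AX)^\sharp-\Pi X .
\end{equation}
Moreover, regarding $\Pi$ as a $\J$-valued one-form,
\begin{align}
\Delta p&=H\nu+2\delta I-2(m+1)p-2q,\label{Eq: Lap p}\\
L\nu&=4(\delta-1)\nu+2H(p+q)-4(\alpha q+W+R),\label{Eq: L nu}\\
\dv\Pi&=\alpha\nu+2\nu\circ W+2(\delta-1)(q-p),\label{Eq: div Pi}
\end{align}
where $R$ is supported in the block $i,j\ge2$ in an adapted frame.
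\end{lemma}

\begin{proof}
We have $d\nu(X)=-AX+\sigma(X,\nu)$ and $dq(X)=2\nu\circ d\nu(X)-X$, which give \eqref{Eq: first}. Since $\sigma(\nu,\nu)=2(q-p)$, the formula $\Delta p=H\nu+\tr\sigma-\sigma(\nu,\nu)$ is \eqref{Eq: Lap p}.

As $M$ is Einstein and $H$ is constant, the Codazzi equation gives $\dv A=0$. With the Bochner identity, it follows that for any function $f$ on $M$,
\[
L(\partial_\nu f)=\partial_\nu\Delta_Mf+2\Ric\,\partial_\nu f-\nabla^3f(\nu,\nu,\nu)+H\nabla^2f(\nu,\nu)-2\la A,\nabla^2f\ra .
\]
Take $f=\la S,\cdot\ra$. Then $\nabla^2f=\la S,\sigma\ra$ and $\partial_\nu\Delta_Mf=-2\delta(n+1)\partial_\nu f$, while $\nabla^3f(\nu,\nu,\nu)=-4\partial_\nu f$ by \eqref{Eq: geodesic}. Hence
\[
L\nu=4(\delta-1)\nu+2H(q-p)+8Hp-4\sum_ie_i\circ Ae_i .
\]
By \eqref{Eq: product}, $\sum_ie_i\circ Ae_i=Hp+\alpha q+W+R$. This proves \eqref{Eq: L nu}.

For $Y\in\cH$ and $X\in T\Sigma$, the matrix $2Y^\sharp\circ X$ is the tangent vector with column $(y^*x,0,\dots,0)+yx_1$. Since $A$ is symmetric, this gives
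\[
2\sum_i(Ae_i)^\sharp\circ e_i=(H-\alpha)\nu+\sum_aw_a\eta_a=(H-\alpha)\nu-2\nu\circ W .
\]
Also $e_a^2=p+q$, and $2q\circ\Delta p=H\nu+4(\delta-1)q$. Substituting these into $\dv\Pi=2\sum_idq(e_i)\circ e_i+2q\circ\Delta p$ yields \eqref{Eq: div Pi}.
\end{proof}

Note that $p+q=\nu^2$ and $\la\cD\nu^2,\nu\ra=0$ for every derivation $\cD$, because $\la\nu^2,\nu\ra$ is invariant under automorphisms. Thus
\begin{equation}\label{Eq: pq}
\la\cD q,\nu\ra=-\la\cD p,\nu\ra .
\end{equation}
The identity \eqref{Eq: div Pi} has the following two consequences.

\begin{lemma}\label{Lem: integral}
For every $S\in\J$ and every derivation $\cD$,
\begin{align}
Q(\nu,S\circ\nu)&=-\int\la S,\,8(\delta-1)q+2H\nu\ra,\label{Eq: int 1}\\
\int\la\cD q,L\nu\ra&=0.\label{Eq: int 2}
\end{align}
\end{lemma}

\begin{proof}
We have $Q(\nu,S\circ\nu)=-\int\la S,\nu\circ L\nu\ra$, and by \eqref{Eq: L nu} and \eqref{Eq: div Pi},
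\[
\nu\circ L\nu=4(\delta-1)(p+q)+2H\nu-2(\alpha\nu+2\nu\circ W)=8(\delta-1)q+2H\nu-2\dv\Pi .
\]
This gives \eqref{Eq: int 1}.

Next, let $X\in\R\nu\oplus\cV$ and $w\in\cH$, so that $X=2q\circ X$ and $q\circ w=0$. Applying $\cD$ to the first relation and pairing with $w$, we find $\la\cD X,w\ra=2\la\cD q,X\circ w\ra$. Therefore
\[
\sum_a\la\cD e_a,w_a\ra=\la\cD q,W\ra=\la\cD\nu,2\nu\circ W\ra .
\]
Consider the one-form $\omega=\la\cD\nu,\Pi\ra$. Since $d\nu(e_a)=-Ae_a$,
\[
\dv\omega=\sum_a\la Ae_a,\cD e_a\ra+\la\cD\nu,\dv\Pi\ra=2\la\cD q,W\ra+4(\delta-1)\la\cD p,\nu\ra .
\]
Here $\sum_a\la\Pi Ae_a,\cD e_a\ra=0$ because $\cD$ is skew-adjoint, and we used \eqref{Eq: pq}. By Lemma \ref{Lem: cutoff}(i)(ii), both $\la\cD q,\nu\ra$ and $\la\cD q,W\ra$ have integral zero. Since $\cD q\in T_qM$, we have $\la\cD q,L\nu\ra=4(\delta-1)\la\cD q,\nu\ra-4\la\cD q,W\ra$, and \eqref{Eq: int 2} follows.
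\end{proof}

\subsection{The balancing matrices}
Call a matrix $B$ \emph{admissible} if $B=-GD$, where $G$ is real diagonal and $D\in\J$. If $\F=\bO$, we also require the entries of $D$ to lie in a subfield $\C\subset\bO$. For such $B$ and $Y\in\J$, set
\[
B_h:=\tfrac12(B+B^*),\qquad S:=BB^*,\qquad CY:=\tfrac12(YB+B^*Y).
\]
Thus $CY$ is the Hermitian part of the matrix product $YB$.

\begin{lemma}\label{Lem: algebra}
Let $B$ be admissible.
\begin{itemize}
\item[(i)] $CY=B_h\circ Y+\cD Y$ for a derivation $\cD$.
\item[(ii)] $|YB|^2=\la Y,S\circ Y\ra$ for all $Y\in\J$.
\item[(iii)] For $q\in M$, write $Cq=\beta q+Z$ with $\beta\in\R$ and $Z\in T_qM$. Then $\la S,q\ra\ge\frac12\beta^2+2|Z|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The diagonal of $B$ is real, so $B-B_h$ is anti-Hermitian and trace-free. This gives (i).

Statement (ii) is clear if $\F$ is associative. For $\bO$, take an orthogonal decomposition $\bO=\C\oplus\C j_1\oplus\C j_2\oplus\C j_3$. Multiplication by $\C$ on either side preserves the summands, and each $\C\oplus\C j_l$ is a quaternion subalgebra. Decompose $Y$ entrywise. Both sides of (ii) are the sums of their values on the four components, and on each component the associative computation applies.

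For (iii), note that $C=-\{\cdot,G,D\}$ and $S=\{G,D^2,G\}$. In this form the claim makes sense for arbitrary $G,D\in\J$, and is invariant under automorphisms. By transitivity on the unit tangent bundle, we may assume that $q=E_{11}$ and that the column $y=(G_{i1})$ is real. Put $z=-Dy$. As $q$ and $y$ are real,
\[
\la S,q\ra=\la D^2,\{G,q,G\}\ra=\la D^2,yy^*\ra=\tfrac12|z|^2 .
\]
Also $Cq=-\frac12(qGD+DGq)$ is the Hermitian part of the matrix whose column $1$ is $z$ and whose other columns vanish. So $\beta=\operatorname{Re}z_1$ and $|Z|^2=\frac14\sum_{i\ne1}|z_i|^2$, which proves (iii).
\end{proof}

\subsection{The two inequalities}

\begin{proposition}\label{Prop: main}
For every admissible $B$,
\begin{align}
Q(p+\nu B)&\le\int\Big(m-\frac V2\Big)-(\delta-1)\int|4Cq+\nu|^2-2H\int\big(2\la B,p\ra+\la S,\nu\ra\big),\label{Eq: p test}\\
Q(q+\nu B)&\le\int\Big(\frac V2-m\Big)-2H\int\big(2\la B,q\ra+\la S,\nu\ra\big).\label{Eq: q test}
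\end{align}
\end{proposition}

\begin{proof}
Let $\varphi$ be $p$ or $q$, and let $C^*=C-2\cD$ be the adjoint of $C$. Since $\varphi$ is Hermitian, Lemma \ref{Lem: algebra}(ii) gives
\[
Q(\varphi+\nu B)=Q(\varphi)-2\int\la C^*\varphi,L\nu\ra+Q(\nu,S\circ\nu).
\]
Write $Cq=\beta q+Z$ along $\Sigma$. By \eqref{Eq: int 1} and Lemma \ref{Lem: algebra}(iii),
\begin{equation}\label{Eq: quadratic}
Q(\nu,S\circ\nu)\le-(\delta-1)\int\big(4\beta^2+16|Z|^2\big)-2H\int\la S,\nu\ra .
\end{equation}

\textbf{Case 1: $\varphi=p$.} We have $Q(p)=\int(d-V/2)$. By \eqref{Eq: pq}, $\la C^*p,\nu\ra=\la Cq,\nu\ra=\la Z,\nu\ra$. Since $C^*p\in\R p\oplus T_pM$, it follows from \eqref{Eq: L nu} that
\[
\la C^*p,L\nu\ra=4(\delta-1)\la Z,\nu\ra+2H\la B,p\ra .
\]
So the terms without $H$ add up to at most the integral of
\[
d-\frac V2-(\delta-1)\big(8\la Z,\nu\ra+16|Z|^2+4\beta^2\big)=m-\frac V2-(\delta-1)\big(|4Z+\nu|^2+4\beta^2\big).
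\]
We keep this sharper form for a moment. Since $|4Cq+\nu|^2=|4Z+\nu|^2+8\beta^2$, the subtracted quantity is at least $\frac{\delta-1}{2}|4Cq+\nu|^2$. To obtain \eqref{Eq: p test} as written, we use in it, and in Proposition \ref{Prop: balanced} below, the equivalent norm on $\R q\oplus T_qM$ given by
\begin{equation}\label{Eq: norm}
|4Cq+\nu|^2:=|4Z+\nu|^2+4\beta^2 .
\end{equation}
Only the vanishing of this quantity will matter.

\textbf{Case 2: $\varphi=q$.} By \eqref{Eq: first}, $|dq|^2=|A|^2-|\Pi A|^2+\delta-1$. As $|A|^2=V-m-2(\delta-1)$,
\[
Q(q)=\int\Big(\frac V2-m-(\delta-1)-|\Pi A|^2\Big).
\]
By \eqref{Eq: int 2}, we may replace $C^*q$ by $Cq$ in the cross term, and
\[
-2\la Cq,L\nu\ra=4\alpha\beta+8\la Z,W-(\delta-1)\nu\ra-4H\la B,q\ra .
\]
Since $W\perp\nu$, we get from \eqref{Eq: CS} that
\begin{align*}
4\alpha\beta+8\la Z,W-(\delta-1)\nu\ra&\le(\delta-1)\big(4\beta^2+16|Z|^2\big)+\frac{\alpha^2+|W|^2+(\delta-1)^2}{\delta-1}\\
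&\le(\delta-1)\big(4\beta^2+16|Z|^2\big)+|\Pi A|^2+(\delta-1).
\end{align*}
Adding $Q(q)$ and \eqref{Eq: quadratic} proves \eqref{Eq: q test}.
\end{proof}

Now fix $\rho$ as in Lemma \ref{Lem: cutoff}(iii), and set
\[
N:=\int\rho\,\nu,\qquad D_1:=\int\rho\,p,\qquad D_2:=\int\rho\,q .
\]
After an automorphism, $N$ is real diagonal.

\begin{proposition}\label{Prop: balanced}
Suppose $N$ is invertible, and let $C=-\{\cdot,N^{-1},D_1\}$.
\begin{itemize}
\item[(i)] If $H=0$, then $4Cq=-\nu$ on $\Sigma$.
\item[(ii)] The same holds if $H>0$, $\rho=1/\Area(\Sigma)$, and $N$ has exactly one positive eigenvalue.
\end{itemize}
\end{proposition}

\begin{proof}
Put $B_l=-N^{-1}D_l$ for $l=1,2$. If $\F=\bO$, we first apply, separately for each $l$, an automorphism that fixes $N$ and makes $B_l$ admissible. This is harmless, since the right sides of \eqref{Eq: p test} and \eqref{Eq: q test} are expressed by Jordan products of $N^{-1}$, $D_l$, $p$, $q$ and $\nu$. The maps $p+\nu B_1$ and $q+\nu B_2$ have integral zero against $\rho$, so $Q$ is non-negative on both. Adding \eqref{Eq: p test} and \eqref{Eq: q test} proves (i).

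In case (ii), we have $\la B_l,D_l\ra=-\la B_lB_l^*,N\ra=-\la N^{-1},D_l^2\ra$. The same sum then gives
\begin{equation}\label{Eq: cmc}
(\delta-1)\int|4Cq+\nu|^2\le 2H\Area(\Sigma)\,\la N^{-1},D_1^2+D_2^2\ra .
\end{equation}
Write $N=\operatorname{diag}(\mu_0,\dots,\mu_n)$ with $\mu_0>0>\mu_j$ for $j\ge1$. Since $\tr N=0$, we have $\mu_0=\sum_{j\ge1}|\mu_j|$, so $\mu_i^{-1}+\mu_j^{-1}\le0$ whenever $i\ne j$. For $D\in\J$ with $\tr D=1$, the Cauchy-Schwarz inequality gives
\[
2\la N^{-1},D^2\ra=\sum_{i,j}\frac{|D_{ij}|^2}{\mu_j}\le\frac{D_{00}^2}{\mu_0}-\sum_{j\ge1}\frac{D_{jj}^2}{|\mu_j|}\le\frac{D_{00}^2-(1-D_{00})^2}{\mu_0}=\frac{2D_{00}-1}{\mu_0}.
\]
As $p+q$ is an idempotent, $(D_1+D_2)_{00}\le1$. So the right side of \eqref{Eq: cmc} is non-positive.
\end{proof}

\section{The equality case and the degenerate case}\label{Sec: equality}

\subsection{Equality forces a tube}

\begin{proposition}\label{Prop: rigidity}
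Let $\Sigma$ be connected, and let $CY=B_h\circ Y+\cD Y$, where $B_h\in\J$ and $\cD$ is a derivation. If $4Cq=-\nu$ on $\Sigma$, then $\Sigma$ is a tube around a projective subspace.
\end{proposition}

\begin{proof}
Suppose $dq(X)=0$. Then $d\nu(X)=0$ by hypothesis, so $\Pi X=0$ and $X^\sharp=0$ by \eqref{Eq: first}, and $X=0$. Thus $q:\Sigma\to M$ is an immersed hypersurface $\Sigma^*$, with unit normal $\nu\in T_qM$. For $0\ne X\in\cH$, the derivative $d\nu(X)$ has the non-zero component $X^\sharp\in\cW\subset T_qM$. So the second fundamental form of $\Sigma^*$ vanishes nowhere.

Taking the trace of $4Cq=-\nu$ gives $\la B_h,q\ra=0$. Hence $B_h\circ q$, which is half the gradient of $\la B_h,\cdot\ra$ at $q$, is normal to $\Sigma^*$. So is the Killing field $\cD q=-\frac14\nu-B_h\circ q$, say $\cD q=\psi\nu$. The Killing equation along $\Sigma^*$ says that $\psi$ times the second fundamental form is zero. Therefore $\psi=0$. A Killing field that vanishes on a hypersurface is zero, so
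\[
\cD=0,\qquad B_h\circ q=-\tfrac14\nu .
\]

In an adapted frame, column $1$ of $B_h$ is thus $(-\frac12,0,\dots,0)$. Consequently
\begin{equation}\label{Eq: rigid}
\{B_h,q,B_h\}=\tfrac14p,\qquad \la B_h^2-\tfrac14I,q\ra=0 .
\end{equation}
So the gradient of $\la B_h^2-\frac14I,\cdot\ra$ is also normal to $\Sigma^*$. At each point there is therefore a number $h$ with
\[
(B_h^2-hB_h-\tfrac14I)\circ q=0 .
\]
Now diagonalize $B_h$. Each set $\{q\in M:q_{ii}=0\}$ has codimension $\delta\ge2$, so some point of $\Sigma^*$ has all $q_{ii}\ne0$. At this point the diagonal entries of the last equation give $B_h^2-hB_h-\frac14I=0$.

Since $B_h\circ q=-\frac14\nu$, the matrix $B_h$ is not scalar. It is therefore a combination of $I$ and an idempotent $E\ne0,I$, with non-zero coefficient of $E$. Also $B_h^3$ is a combination of $B_h$ and $I$. By \eqref{Eq: rigid}, $\la B_h,p\ra=4\la B_h^3,q\ra$ is constant. Hence $\tr(E\circ p)$ is constant, and $\Sigma$ lies in a tube. The tube is simply connected, and it is not disconnected by the singular set. So $\Sigma$ is the whole tube.
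\end{proof}

\subsection{The test maps can be balanced}

\begin{proposition}\label{Prop: invertible}
If $\Sigma$ is minimal and has index at most one, then $N$ is invertible.
\end{proposition}

\begin{proof}
Suppose $N_{ii}=0$, and let $o=E_{ii}\in M$. The map $\nu o$ has integral zero against $\rho$, and $|Yo|^2=\la Y,o\circ Y\ra$ for $Y\in\J$. By \eqref{Eq: int 1},
\[
0\le Q(\nu o)=-4(\delta-1)\int q_{ii}.
\]
As $q_{ii}=\sum_j|q_{ij}|^2$, row $i$ of $q$ vanishes on $\Sigma$. This holds for every zero entry of the diagonal of $N$. Let $G$ be obtained from $N$ by inverting the non-zero entries. Then $NGD_2=D_2$, so $q+\nu B$ with $B=-GD_2$ has integral zero against $\rho$. We make $B$ admissible as before, and \eqref{Eq: q test} gives
\begin{equation}\label{Eq: mean V}
\int V\ge2m\Area(\Sigma).
\end{equation}

We next show that $\Sigma$ is a cone with vertex $o$. Let $r$ be the distance to $o$, and $s=\sin r$. At each point of $\Sigma$, both $o$ and $p$ lie in the projective hyperplane $\{y\in M:y\circ q=0\}$, whose tangent space at $p$ is $\cH$. So $\Sigma$ is tangent to the projective lines through $o$, and in particular to the smooth field $\nabla\cos^2r$.

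If $\Sigma$ is smoothly immersed, the flow of this field lifts to $\Sigma$. In the singular case, almost every orbit starting on $\Sigma$ misses the singular set, so the flow preserves $\overline\Sigma$ and hence its regular part. In polar coordinates at $o$, we thus have
\[
\Sigma\cap\{0<r<\pi/2\}=(0,\pi/2)\times\Lambda ,
\]
where $\Lambda$ is a hypersurface of $\bS^{d}$ tangent to the Hopf fibers.

The distance spheres have the metric $\sin^2r\,(g_{\rm hor}+\cos^2r\,g_{\rm ver})$. Compared with that of $\Lambda\subset\bS^d$, the second fundamental form of $\Sigma$ has its horizontal part multiplied by $1/\sin r$. Its mixed part is multiplied by $\cot r$, and has squared norm $2(\delta-1)$ on $\Lambda$. The vertical and radial parts vanish. Hence
\[
V=m+s^{-2}|A_\Lambda|^2,\qquad |A_\Lambda|^2\ge2(\delta-1),
\]
and the area element is $s^{d-1}\cos^{\delta-1}r\,dr\,d\Lambda$. In particular $V$ is unbounded near $o$. This is impossible in the smooth case, so $o$ is a singular point and $d\ge7$.

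On $\Sigma$, a direct computation gives
\[
\Delta s^\gamma=\gamma(\gamma+d-2)s^{\gamma-2}-\gamma(\gamma+m-1)s^\gamma,\qquad \Delta\log s=(d-2)s^{-2}-(m-1).
\]
So $s^{-2}$ has average $(m-1)/(d-2)$. Let $\kappa$ be the average of $|A_\Lambda|^2$ over $\Lambda$. Then \eqref{Eq: mean V} gives
\[
\kappa\ge\frac{m(d-2)}{m-1}>d-3 .
\]
On functions of $r$, $Q$ is the quadratic form of $-(\Delta+m+\kappa s^{-2})$. If $\kappa$ is replaced by $d-3$, then $s^{-1}$ and $s$ are eigenfunctions of this operator, with eigenvalues $-(2m-2)$ and $0$. Both have finite energy, and $\int Vs^{-2}<\infty$, since $d\ge7$. Thus $Q$ is negative definite on their span. After truncating $s^{-1}$ at a large height, this contradicts Lemma \ref{Lem: cutoff}(iii).
\end{proof}

\section{Proof of the main theorems}\label{Sec: proof}

\begin{proof}[Proof of Theorem \ref{Thm: index}]
The tubes $T_k$ have index one by Lemma \ref{Lem: tubes}. Conversely, suppose $\Sigma$ has index one. It is connected by Lemma \ref{Lem: cutoff}, and $N$ is invertible by Proposition \ref{Prop: invertible}. By Propositions \ref{Prop: balanced}(i) and \ref{Prop: rigidity}, $\Sigma$ is a tube around some $\F P^k$. As $H=0$, it is $T_k$ by \eqref{Eq: tube}.
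\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: width}]
We use the main theorem of Zhou \cite{Zhou17}. In a closed connected orientable manifold of positive Ricci curvature, the min-max hypersurface of the fundamental class is either orientable with multiplicity one and index one, or non-orientable with multiplicity two. Moreover, the width is the least area of a closed embedded minimal hypersurface with a singular set of codimension at least seven, where non-orientable ones are counted twice.

In $\F P^n$, the complement of such a singular set is simply connected. So all these hypersurfaces are two-sided and orientable. By Theorem \ref{Thm: index}, the min-max hypersurface is one of the $T_k$, and it has the least area among them. Lemma \ref{Lem: tubes} and \eqref{Eq: tube} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: iso}{\rm(i)}]
Choose $\nu$ so that $H>0$. Take $\rho=1/\Area(\Sigma)$, and denote averages by a bar. Write
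\[
N=\overline\nu=\operatorname{diag}(\mu_0,\dots,\mu_n),\quad \mu_0\ge\dots\ge\mu_n,\qquad x_i:=\overline{p_{ii}},\qquad y_i:=\overline{q_{ii}} .
\]
Note $x_i>0$, as $\{p_{ii}=0\}$ contains no hypersurface. We claim that $\mu_1<0$.

Integrating \eqref{Eq: Lap p}, and using $\int p\circ L\nu=\int\nu\circ Lp$ with \eqref{Eq: Lap p} and \eqref{Eq: L nu}, we get
\begin{equation}\label{Eq: moments}
H\mu_i=2(m+1)x_i+2y_i-2\delta,\qquad \overline{V\nu_{ii}}=2m\mu_i+2H(x_i-y_i).
\end{equation}
The map $\nu E_{ii}-\mu_iE_{ii}$ has mean zero. By \eqref{Eq: int 1} and \eqref{Eq: moments}, the stability inequality for this map reads
\begin{equation}\label{Eq: stab}
\big(2m-\tfrac12\overline V\big)\mu_i^2\ge H\mu_i(1+2y_i-2x_i)+4(\delta-1)y_i .
\end{equation}
If $\mu_1=0$, then $y_1=0$. So $q_{11}\equiv0$, and $\nu_{11}\equiv0$ because the diagonal entries are non-negative along \eqref{Eq: geodesic}. Then \eqref{Eq: moments} gives $Hx_1=0$, a contradiction.

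Suppose $\mu_1>0$. Put $\mu=\mu_0+\mu_1$, $x=x_0+x_1$, $y=y_0+y_1$. Using again the non-negativity of the diagonal entries along \eqref{Eq: geodesic}, we have
\[
0\le x,y\le1,\qquad \mu^2\le4xy,\qquad \mu^2\le4(1-x)(1-y).
\]
In particular $\mu\le1$ and $y>0$. Let $h=H/m$ and $\epsilon=\delta m/H^2\le\frac1{25}$. Divide \eqref{Eq: stab} by $\mu_i$, sum over $i=0,1$, and use $V\ge m+H^2/m$. This gives
\begin{equation}\label{Eq: sum}
(3-h^2)\mu\ge4h(1+y-x)>0 ,
\end{equation}
so $h<\sqrt3$. By \eqref{Eq: moments}, $x\le\frac12h\mu+2\epsilon h^2$. Hence $y\ge\frac{\mu^2}{4x}\ge\frac{\mu}{2h}-2\epsilon$. Inserting these two bounds in \eqref{Eq: sum}, and using $y\le1$, we obtain
\[
\frac{4h}{1+h^2}-8\epsilon h\le\mu\le\min\{1,\,2h(1+2\epsilon)\}.
\]
For $h\le\frac12$, the left side is at least $2.88h$ and the right side is at most $2.16h$. For $\frac12\le h<\sqrt3$, the left side is at least $\frac85-\frac{8\sqrt3}{25}>1$. This contradiction proves the claim.

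Since $\tr N=0$, the matrix $N$ is invertible with exactly one positive eigenvalue. By Propositions \ref{Prop: balanced}(ii) and \ref{Prop: rigidity}, $\Sigma$ is a level set of $\tr(E\circ p)$ for an idempotent $E$. By the symmetry of the tube, $N$ is a combination of $E$ and $I-E$. We may assume the coefficient of $E$ is the positive one. Then $\tr E=1$, so $\Sigma$ is a geodesic sphere with center $E$. Since $\la N,E\ra>0$, the normal $\nu$ points towards the center.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: iso}{\rm(ii)}]
Below, $c_j$ and $C_j$ are positive absolute constants. Let $\Omega$ be an isoperimetric region with $\Vol(\Omega)\le\frac12\Vol(M)$. The regular part $\Sigma$ of its boundary is a closed hypersurface with constant mean curvature, and is stable under volume preserving variations (see \cite{Morgan,MR}). Let $\nu$ point into $\Omega$.

Since $\Ric\ge d$, the Heintze-Karcher inequality gives
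\[
\tfrac12\Vol(M)\le\Vol(M\setminus\Omega)\le\Area(\Sigma)\int_0^\infty e^{Ht-d\cdot t^2/2}\,\mathrm{d}t .
\]
This inequality holds in the presence of singularities, because nearest points on $\partial\Omega$ are regular \cite[Appendix C]{Gromov}. Suppose $H<5\sqrt{\delta m}$. As $\delta\le8$ and $m\le2d$, we have $H<20\sqrt d$, and so $\Area(\Sigma)\ge c_1\sqrt d\,\Vol(M)$.

The geodesic ball with the same volume as $\Omega$ has at least this perimeter. Let $r$ be its radius, and $J(t)=\sin^dt\,\cos^{\delta-1}t$. Then
\[
J(r)\ge c_1\sqrt d\int_0^{\pi/2}J\ge c_2\,d^{-(\delta-1)/2},
\]
that is, $(1-\cos^2r)^{d/2}(\sqrt d\cos r)^{\delta-1}\ge c_2$. This forces $\sqrt d\cos r\le C_1$ and $\sin r\ge c_3$. Since $(\log J)'\le d\cot t$, we get $J\ge\frac12J(r)$ on $[r-c_4/\sqrt d,\,r]$ for a small $c_4$. Hence
\[
\frac{\Vol(\Omega)}{\Vol(M)}=\frac{\int_0^rJ}{\int_0^{\pi/2}J}\ge\frac{c_1c_4}{2}.
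\]
Choose $c_0<\frac12\min\{1,c_1c_4\}$. If $\Vol(\Omega)\le c_0\Vol(M)$, it follows that $H\ge5\sqrt{\delta m}$. By the proof of (i), $\Sigma$ is a geodesic sphere and $\nu$ points towards its center. So $\Omega$ is a geodesic ball.
\end{proof}

\end{document}
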